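# On the relations in the cohomology ring of the moduli space of rank $r$ vector bundles on a curve

Claude

*Autonomous unpublished manuscript*

*Abstract.* We extend the recursive presentation of the cohomology of the moduli space of stable bundles with fixed determinant from rank 2 to every rank $r$ and coprime degree. One recurrence, independent of the genus $g$, yields $2^{r-2}$ explicit relations, and all other relations are obtained from these by applying explicit derivations. The number $2^{r-2}$ is minimal when $g\ge r-1$. The derivations cannot be dispensed with: the invariant subring for the mapping class group is a complete intersection only in rank 2, and we find the exact order of growth in $g$ of its number of relations.

*2020 Mathematics Subject Classification.* Primary: 14H60, 14D20. Secondary: 14F25.

## 1. Introduction

Fix coprime integers $r\ge2$ and $d$, and a smooth complex projective curve $C$ of genus $g\ge2$. The stable bundles on $C$ of rank $r$ with a given determinant of degree $d$ form a smooth projective variety $\mathcal N_g$ of dimension $(r^2-1)(g-1)$. Its rational cohomology is generated by the Künneth components of the Chern classes of a universal bundle [AB]. The subring $H_I^*(\mathcal N_g)$ fixed by the mapping class group is a quotient $R/I_g$ of a polynomial ring $R$ which does not depend on $g$.

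For $r=2$ one has $R=\mathbb Q[\alpha,\beta,\gamma]$. King and Newstead [KN, Theorem 3.1], and independently Zagier [Za], Baranovsky [Ba] and Siebert and Tian [ST], proved that $I_g=(\zeta_g,\zeta_{g+1},\zeta_{g+2})$, where
$$\zeta_0=1,\qquad \zeta_{n+1}=\alpha\zeta_n+n^2\beta\zeta_{n-1}+2n(n-1)\gamma\zeta_{n-2}.\tag{1.1}$$
Complete sets of relations for the whole ring were found by Kirwan [Ki] in rank 2, by Earl [Ea] in rank 3, and by Earl and Kirwan [EK] in general. These sets are indexed by the homology of moduli spaces of lower rank, and so grow exponentially with $g$. Daemi, Iida and Scaduto [DIS], who study Earl's relations in connection with instanton homology, point out that no concise presentation like (1.1) is available even in rank 3.

Our main result (Theorem 3.1) is such a presentation in every rank. It consists of $2^{r-2}$ relations, built from a single recursively defined sequence, and a family of derivations which produce the rest. In rank 2 the one relation is $\zeta_g$, and the theorem of [KN] follows (Remark 3.3). We also show (Theorem 3.4) that $H_I^*(\mathcal N_g)$ is never a complete intersection for $r\geq3$, and that the minimal number of generators of $I_g$ has order exactly $g^{\nu(r)}$, where
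$$\nu(r)=\Big\lfloor \frac{r^2}4\Big\rfloor+\binom{\lfloor r/2\rfloor}2-1 .$$
Thus a presentation of bounded size in the ordinary sense exists only in rank 2.

Several ideas are borrowed. Our even derivations are a symplectically invariant variant of the Virasoro derivations of Bojko, Lim and Moreira [BLM]. Lim and Moreira [LM] showed that such operators preserve the ideal of relations for quiver moduli and for sheaves on certain surfaces; see also [KLMP]. The use of the Harder–Narasimhan stratification follows [Ki] and [EK]. The residue calculation is a version in families of Marian and Oprea's proof of the Vafa–Intriligator formula [MO]. The first step of Lemma 5.1 resembles Rasul's elimination of $f$-classes on Quot schemes [Ra]. The main new point is that the relations modulo the derivations can be computed exactly. For $g\ge r-1$, subsheaves of rank $k$ contribute a copy of the cohomology of the Grassmannian $Gr(k-1,r-2)$.

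Section 2 collects the background, and Section 3 states the results. The main theorem is proved in Sections 4 and 5, and the other results in Section 6.

## 2. Preliminary results

Coefficients are rational throughout. The *weight* $\operatorname{wt}$ of a class is half its degree. A dot denotes the derivative of a function of one variable.

Choose a symplectic basis $\epsilon_1,\dots,\epsilon_{2g}$ of $H^1(C)$ with $\epsilon_i\epsilon_{i+g}=\omega$, the class of a point. A *vector* is a $2g$-tuple $\xi=(\xi^i)$ of odd elements, identified with $\sum\xi^i\epsilon_i$. Put
$$\theta(\xi)=\sum_{i=1}^g\xi^i\xi^{i+g},\qquad \xi^{*i}=\partial\theta/\partial\xi^i,\qquad \langle\eta,\xi\rangle=\sum_{i=1}^{2g}\eta^i\xi^{*i}.$$
Then $\xi^2=-2\theta(\xi)\omega$ and $\theta(\xi+\eta)=\theta(\xi)+\langle\eta,\xi\rangle+\theta(\eta)$. We use the fundamental theorem of skew invariant theory for $Sp=Sp(2g)$ [Th]. It says that the invariants in the exterior algebra on vectors $\xi_1,\xi_2,\dots$ are generated by the $\langle\xi_m,\xi_n\rangle$, and that the relations among these are generated by the coefficients of $\theta(\sum u_m\xi_m)^{g+1}$ as a polynomial in the $u_m$.

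Let $E$ be the universal bundle for the stack $Bun_{r,d}$ of all bundles of rank $r$ and degree $d$. Write $c_n(E)=a_n+b_n+f_n\omega$, so that $f_1=d$. By [AB], the ring $H=H^*(Bun_{r,d})$ is free graded commutative on the $a_n$, the $b_n^i$ and $f_2,\dots,f_r$, and it surjects onto the cohomology of any open union of Harder–Narasimhan strata. Let $\mathfrak m$ be its ideal of elements of positive degree, and $I$ the kernel of restriction to the semistable locus. If $\bar I$ is the image of $I$ in $\bar H=H/(a_1,b_1^i)$, then $H^*(\mathcal N_g)=\bar H/\bar I$ ([AB, §9], [LMP, §1.2]). Put $\gamma_{mn}=\langle b_m,b_n\rangle$. The polynomial ring
$$R=\mathbb Q[a_n,f_n,\gamma_{mn}: 2\le m\le n\le r]$$
maps onto $\bar H^{Sp}$, and $I_g$ is the preimage of $\bar I^{Sp}$.

Introduce formal roots by writing $c(E)=\prod_{j=1}^r(1+x_j+\xi_j+w_j\omega)$, with $\sum w_j=d$. For $u\in\mathbb Q[x]$ the elements
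$$A(u)=\sum u(x_j),\qquad B(u)=\sum u(x_j)\xi_j,\qquad F(u)=\sum\big(u(x_j)w_j-\dot u(x_j)\theta(\xi_j)\big)$$
are combinations of Künneth components of the Chern character, and they generate $H$. Since the Vandermonde determinant is non-zero, $H$ embeds in the free algebra on the roots modulo $\sum w_j=d$. A class is therefore determined by its specialisations at integer points $w$. These are its values on the universal direct sums of line bundles of degrees $w_j$.

For $v\in\mathbb Q[x]$ define the vector fields
$$L[v]=\sum_j\Big(v(x_j)\frac{\partial}{\partial x_j}+\frac12\dot v(x_j)\sum_i\xi_j^i\frac\partial{\partial\xi_j^i}\Big),\qquad Q^i[v]=\sum_jv(x_j)\frac\partial{\partial\xi^i_j}.$$
They are derivations of $H$, since they act on $A(u),B^{i'}(u),F(u)$ as follows:
$$\begin{array}{llll}L[v]:&A(v\dot u),&B^{i'}(v\dot u+\tfrac12\dot vu),&F(v\dot u);\\ Q^i[v]:&0,&\delta_{ii'}A(vu),&-B^{*i}(v\dot u).\end{array}\tag{2.1}$$
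The $Q$'s anticommute, and the bracket of an $L$ with a $Q$ is a $Q$. Write $L_n=L[x^{n+1}]$ and $Q_n^i=Q^i[x^n]$. These have weights $n$ and $n-\frac12$. Let $\mathcal D$ be the set of all $L_n$ and $Q_n^i$ with $n\ge1$.

The operators $L_{-1}$ and $Q_0^i$ translate the roots. Their common kernel maps isomorphically to $\bar H$, which gives a decomposition $H=\bar H\otimes\mathbb Q[a_1]\otimes\Lambda(b_1)$. A derivation $D$ of $H$ thus induces a derivation $\bar D$ of $\bar H$: apply $D$ on the first factor and then set $a_1=b_1=0$. An ideal of $\bar H$ is called *differential* if it is preserved by $\bar D$ for all $D\in\mathcal D$.

We next recall how subsheaves give relations. For $0<k<r$ put
$$l=r-k,\qquad e_k=\lfloor kd/r\rfloor+1,\qquad c=c(k,e)=kl(g-1)+re-kd .$$
We always take $e\ge e_k$, so that $c>0$. Let $Quot_{k,e}$ be the stack of pairs $E'\subset E$, where $E'$ is a subsheaf of rank $k$ and degree $e$. It is smooth, and is proper over $Bun_{r,d}$. Its dimension is $\dim Bun_{r,d}-c$. Denote its image by $Y_{k,e}$, and put $H'=H^*(Bun_{k,e})$ and $H''=H^*(Bun_{l,d-e})$. Push-forward gives an $H$-linear map
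$$\pi_{k,e}:H\otimes H'\to I,$$
which raises weights by $c$. The roots of $E'$ are written $y_s+\eta_s+w'_s\omega$, and $A',B',F',D'$ refer to $H'$. We put
$$S=\mathbb Q[y_1,\dots,y_k]^{\mathfrak S_k}\subset H',\qquad \sigma=y_1\cdots y_k,\qquad p(x)=\prod_s(x-y_s),\qquad \Delta=\prod_{s\ne s'}(y_s-y_{s'}).$$

**Proposition 2.1.** *The ideal $I$ is the sum of the images of the $\pi_{k,e}$.*

*Proof.* We use the coarse stratification of [EK, §3]. Order the pairs $(k,e)$ first by slope and then by rank. Let $U_{k,e}$ be the complement of the loci $Y$ belonging to later pairs. Over $U_{k,e}$, the stack $Quot_{k,e}$ embeds as the closed stratum of bundles whose maximal destabilising subbundle has type $(k,e)$. The cohomology of this stratum is a quotient of $H'\otimes H''$, and hence of $H\otimes H'$.

By the Gysin sequence, a class vanishing on $U_{k,e}\setminus Y_{k,e}$ can be made to vanish on $U_{k,e}$ by subtracting an element of the image of $\pi_{k,e}$. Start with a homogeneous element of $I$ and repeat this step. The codimension of the complement of $U_{k,e}$ tends to infinity, so we reach zero. ∎

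Direct sum induces a surjection $H\otimes H'\to H'\otimes H''$, which commutes with the derivations. Let $J$ be its kernel. Over $H'$, the ring $H\otimes H'$ is freely generated by the non-constant Künneth components of $c_1(E-E'),\dots,c_r(E-E')$. The ideal $J$ is generated by the components of $c_n(E-E')$ for $l<n\le r$, and it contains those for all $n>l$.

**Lemma 2.2.** *$\pi_{k,e}(J)$ lies in the image of $\pi_{k,e+1}$.*

*Proof.* On the bundle $\mathbb P(E')$ over $Quot_{k,e}\times C$, let $V$ be the zero scheme of $\mathcal O(-1)\to E$. It parametrises chains $E'\subset E'_+\subset E$ with $E'_+/E'$ of length one. So it is also a $\mathbb P^{k-1}$-bundle over $Quot_{k,e+1}\times C$, and it has the expected codimension $r$. Hence $c_{l+1+n}(E-E')$ is the push-forward of $c_1(\mathcal O(1))^n$ from $V$.

On $V$, this class and the classes from $H'$ are polynomials in the classes of $E'_+$, the classes from $C$ and the hyperplane class of the second projective bundle. Pushing forward through $Quot_{k,e+1}$ gives the result. ∎

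Let $\int d\eta$ extract the coefficient of $\prod_s\theta(\eta_s)^g/g!$. Put
$$\Omega=\Delta^{1-g}\prod_{s,j}(y_s-x_j)^{g-1+w'_s-w_j}\exp\Big(-\frac{\theta(\eta_s-\xi_j)}{y_s-x_j}\Big).$$

**Proposition 2.3.** *At every integer point $w$, and with a sign independent of $w$ and $\phi$,*
$$\pi_{k,e}(\phi)=\pm\sum_{j_1<\dots<j_k}\ \sum_{w'\in\mathbb Z^k,\ \sum w'_s=e}\operatorname*{Res}_{y_s=x_{j_s}}\int d\eta\ \phi\,\Omega .\tag{2.2}$$

*Proof.* Pull back to the family $E=\bigoplus M_j$ over a product of Jacobians, with the torus scaling the line bundles $M_j$. The push-forward becomes that of the equivariant virtual class of the relative Quot scheme, whose virtual relative tangent bundle is $RHom(E',E)-RHom(E',E')$. Apply the virtual localisation formula [GP], as in [MO, §3].

The fixed subsheaves are the sums $\bigoplus M'_s$ with $M'_s\subset M_{j_s}$ of degree $w'_s$. Each fixed locus is a family of products of symmetric powers of $C$, with its usual fundamental class. By Grothendieck–Riemann–Roch, $RHom(M'_s,M_j)$ has equivariant Euler class
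$$(x_j-y_s)^{w_j-w'_s+1-g}\exp\big(-\theta(\eta_s-\xi_j)/(x_j-y_s)\big).$$
In the product of the corresponding classes of $RHom(M'_s,M'_{s'})$ over $s\ne s'$ the exponentials cancel, leaving $(-1)^{(k-1)e}\Delta^{1-g}$.

The $s$th symmetric power is the projectivisation of $RHom(M'_s,M_{j_s})$ over the Jacobian. Up to sign, one integrates over it by dividing by the Euler class of this complex, taking the residue at $y_s=x_{j_s}$, and integrating over $\eta_s$. This gives the terms of (2.2) with $w'_s\le w_{j_s}$ for all $s$. The other terms have no residue, because $\theta^{g+1}=0$. ∎

In particular, $\pi_{k,e}$ is $Sp$-equivariant.

## 3. Main results

Define polynomials in $y$ by
$$\sum_{n=0}^r(-1)^nc_n(E)\,y^{r-n}=P(y)-b(y)-f(y)\omega,\qquad \Gamma(y)=\theta(b(y)).$$
After setting $a_1=b_1=0$, the coefficients of $P$, $f$ and $\Gamma$ may be read in $R$. Let $Z(y)=\sum_{n\ge0}z_ny^{-d-n}$ be the solution with $z_0=1$ of
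$$P\dot P^2\dot Z=\big(\dot\Gamma\dot P-\Gamma\ddot P-f\dot P^2\big)Z.\tag{3.1}$$
This equation is a recurrence, which expresses $nz_n$ linearly in terms of the preceding $3r-2$ terms. It does not involve $g$.

Given $k$, let $\tilde p(x)$ be the polynomial part of $P(x)/p(x)$, and put $\mathcal E=\prod_s\tilde p(y_s)$. Let $\lambda$ be a partition with at most $k-1$ rows and at most $l-1$ columns, and let $s_\lambda\in S$ be its Schur polynomial. Define
$$\zeta_g^{k,\lambda}=\sum_{m\in\mathbb Z^k,\ \sum m_s=e_k}\big[y_1^{-1}\cdots y_k^{-1}\big]\ s_\lambda\,\mathcal E^g\,\Delta\prod_{s=1}^kP(y_s)^{m_s-1}Z(y_s)\ \in R.\tag{3.2}$$
The bracket extracts a coefficient in the expansion at infinity. Only finitely many terms are non-zero, and the genus appears only as the exponent of $\mathcal E$. The element $\zeta^{k,\lambda}_g$ has weight $c(k,e_k)+|\lambda|$. The number of pairs $(k,\lambda)$ is $\sum_k\binom{r-2}{k-1}=2^{r-2}$.

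**Theorem 3.1.** *Let $\bar I$ be the ideal of relations of $H^*(\mathcal N_g)$.*

i) *$\bar I$ is a differential ideal, and $\zeta_g^{k,\lambda}\in I_g$ for all $(k,\lambda)$.*

ii) *$\bar I$ is the smallest differential ideal containing the $2^{r-2}$ classes $\zeta_g^{k,\lambda}$.*

iii) *If $g\ge r-1$, then $\bar I$ cannot be generated as a differential ideal by fewer than $2^{r-2}$ elements.*

The proof does not use coprimality, so the theorem also holds for the stack of semistable bundles with fixed determinant of any degree. We do not determine the minimal number of generators when $g<r-1$.

**Corollary 3.2.** *$\bar I^{Sp}$ is the smallest ideal of $\bar H^{Sp}$ which contains the $\zeta_g^{k,\lambda}$ and is preserved by the operators $\bar L_n$, $\sum_ib_m^i\bar Q_n^i$ and $\langle\bar Q_m,\bar Q_n\rangle$, for $m,n\geq1$.*

*Remark 3.3.* Take $r=2$ and $d=1$. The usual generators are $\alpha=2f_2$, $\beta=-4a_2$, $\psi=b_2$ and $\gamma=-2\theta(\psi)$. Write $Z=y^{-1}G(t)$ with $t=-1/(2y)$. Then (3.1) becomes
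$$(1-\beta t^2)\dot G=(\alpha+\beta t+2\gamma t^2)G,$$
so $G=\sum\zeta_nt^n/n!$ with $\zeta_n$ as in (1.1). The only class (3.2) is $(-1)^g\zeta_g/g!$.

Since $x_2=-x_1$ and $\xi_2=-\xi_1$, the derivations $\bar Q_{2n}$ and $\bar L_{2n-1}$ vanish. Moreover $\bar Q_{2n+1}$ is a multiple of $\beta^n\bar Q_1$, and $\bar L_{2n}$ is a $\mathbb Q[\beta]$-combination of the grading operator and $\sum\psi^i\bar Q_1^i$. So the whole ideal $\bar I$ is generated from $\zeta_g$ by the derivations
$$\bar Q^i_1=-\tfrac12\beta\,\partial/\partial\psi^i-2\psi^{*i}\,\partial/\partial\alpha .$$
Put $\partial=\beta\partial_\gamma-2\partial_\alpha$. On invariants one has $\sum\psi^i\bar Q_1^i=-\gamma\partial$ and $\langle\bar Q_1,\bar Q_1\rangle=g\beta\partial-\gamma\partial^2$. The equation for $G$ gives $\partial\zeta_n=-2n\zeta_{n-1}$, and therefore
$$\langle\bar Q_1,\bar Q_1\rangle\zeta_n=-2\big(\zeta_{n+1}-\alpha\zeta_n+n(g-n)\beta\zeta_{n-1}\big).$$
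Also $\gamma\zeta_{n-1}\in(\zeta_n,\zeta_{n+1},\zeta_{n+2})$ by (1.1). Thus $(\zeta_g,\zeta_{g+1},\zeta_{g+2})$ is the smallest ideal containing $\zeta_g$ which is stable under both operators, and it contains $\gamma^{g+1}$. By Corollary 3.2 it equals $I_g$. This is [KN, Theorem 3.1].

**Theorem 3.4.** *Let $\mu_g$ be the minimal number of generators of the ideal $I_g\subset R$.*

i) *For each $g\ge2$, the ring $H_I^*(\mathcal N_g)$ is a complete intersection if and only if $r=2$.*

ii) *There are constants $C_1,C_2>0$, independent of $g$, such that $C_1g^{\nu(r)}\le\mu_g\le C_2g^{\nu(r)}$.*

For $r=2,3,4,5,6$ the exponent is $0,1,4,6,11$.

## 4. Proof of Theorem 3.1(i)

Write $v[y,x]=(v(y)-v(x))/(y-x)$, with $v[y,y]=\dot v(y)$. The derivations act on both factors of $H\otimes H'$.

**Proposition 4.1.** *For $D=L[v]$ or $Q^i[v]$, with any $v\in\mathbb Q[x]$, there is an element $T_D\in H\otimes H'$ such that*
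$$D\,\pi_{k,e}(\phi)=\pi_{k,e}(D\phi+T_D\phi).$$

*Proof.* Apply $D$ to (2.2) and integrate by parts in $y$ and $\eta$. This gives the formula with $T_D=D\log\Omega+\operatorname{div}D'$. Here $D$ acts on both sets of roots, $\operatorname{div}Q'^i[v]=0$ and $\operatorname{div}L'[v]=(1-g)\sum\dot v(y_s)$. Explicitly,
$$T_{Q^i[v]}=-\sum_{s,j}v[y_s,x_j]\,(\eta_s-\xi_j)^{*i},$$
$$\begin{aligned}T_{L[v]}=(1-g)\sum_{s,s'}v[y_s,y_{s'}]+\sum_{s,j}\Big(&g-1+w'_s-\theta(\eta_s)\partial_y-w_j+\theta(\xi_j)\partial_x\\&+\tfrac12\langle\eta_s,\xi_j\rangle(\partial_y-\partial_x)\Big)v[y_s,x_j].\end{aligned}\tag{4.1}$$
Since $v[y,x]$ is a polynomial, these are polynomials in the classes $A,B,F,A',B',F'$. ∎

By Proposition 2.1, all these derivations preserve $I$. The cases $L_{-1}$ and $Q_0^i$ show that $I=\bar I\otimes\mathbb Q[a_1]\otimes\Lambda(b_1)$. It follows that $\bar I$ is a differential ideal. Each $D\in\mathcal D$ sends $a_1$ and $b_1^i$ into $\mathfrak m$, so the isomorphism
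$$I/\mathfrak mI\cong\bar I/\mathfrak m\bar I\tag{4.2}$$
carries $D$ to $\bar D$.

For the rest of this section we retain $a_1$ and $b_1$ in the definitions of $Z$ and $\mathcal E$. For $\phi\in S[a_1,\dots,a_r]$ put
$$\Theta_\phi(q)=\sum\phi\,\mathcal E^{g-1}\prod_sZ(y_s),$$
where the sum is over the $k$-element subsets $\{y_1,\dots,y_k\}$ of the roots of $P(y)=q$, and is expanded at $q=\infty$.

**Proposition 4.2.** *$\pi_{k,e}(\phi)=\pm[q^{-e}]\,\Theta_\phi(q)$. In particular, $\zeta_g^{k,\lambda}$ and $\pm k!\,\pi_{k,e_k}(s_\lambda)$ have the same image in $\bar H$.*

*Proof.* Fix an integer point $w$, and take the $x_j$ to be general complex numbers. In terms of the roots,
$$\frac bP=\sum_j\frac{\xi_j}{y-x_j},\qquad \frac fP=\sum_j\Big(\frac{w_j}{y-x_j}-\frac{\theta(\xi_j)}{(y-x_j)^2}\Big)+\frac\Gamma{P^2}.$$
Logarithmic differentiation now shows that the solution of (3.1) is
$$Z(y)=\prod_j(y-x_j)^{-w_j}\exp\Big(\frac{\Gamma}{P\dot P}-\sum_j\frac{\theta(\xi_j)}{y-x_j}\Big).$$
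This is a rational function, since the exponent is nilpotent. Completing the square in each $\eta_s$ gives
$$\int d\eta\ \Omega=\pm\Delta^{1-g}\prod_sP(y_s)^{w'_s-1}\dot P(y_s)^gZ(y_s).$$

Use $q_s=P(y_s)$ as a coordinate near $x_{j_s}$. The sum over $w'$ in (2.2) then sets every $q_s$ equal to $q$ and extracts the coefficient of $q^{-e}$. When the $y_s$ are distinct roots of $P-q$, we have
$$P-q=p\tilde p,\qquad \prod_s\dot P(y_s)=\Delta\,\mathcal E.\tag{4.3}$$
So $\pm\pi_{k,e}(\phi)$ is the coefficient of $q^{-e}$ in the expansion of the rational function $\Theta_\phi$ at $q=0$.

To pass to the expansion at infinity, we show that $\Theta_\phi$ is a Laurent polynomial. Any other pole would lie at a critical value of $P$, where two roots $y_\pm$ meet. Put $\tau=y_+-y_-$. Since $\Gamma(y)^{g+1}=0$, each $Z(y_\pm)$ has a pole of order at most $g$ in $\tau$.

If a subset contains exactly one of $y_\pm$, then $\tau$ divides $\mathcal E$, so its term has at most a simple pole. If it contains both, the exponent in $Z(y_+)Z(y_-)$ is even in $\tau$ and has at most a simple pole, so the term is regular. Thus $\Theta_\phi$ has at most a simple pole in $\tau$. As it is even in $\tau$, it is regular. This proves the first statement.

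By (4.3), $k!\,\Theta_\phi$ is the sum of $\phi\,\mathcal E^g\Delta\prod Z(y_s)/\dot P(y_s)$ over all $k$-tuples of roots; tuples with a repetition contribute zero. For a Laurent series $G$ in $1/y$, the substitution $q=P(y)$ gives
$$[q^{-m}]\sum_{P(y)=q}G(y)/\dot P(y)=[y^{-1}]\,P^{m-1}G .$$
Applying this in each variable gives (3.2). ∎

This completes the proof of Theorem 3.1(i).

## 5. Proof of Theorem 3.1(ii) and (iii)

Put $K=\mathfrak mI+\sum_{D\in\mathcal D}D(I)$. By (4.2) and induction on degree, homogeneous elements generate $\bar I$ as a differential ideal if they span $I/K$. Conversely, any set of generators spans $I/K$. So we must show that the classes $\pi_{k,e_k}(s_\lambda)$ span $I/K$, and that they are independent there when $g\ge r-1$.

By Proposition 4.1, $\pi_{k,e}$ induces a map $W\to I/K$, where
$$W=(H\otimes H')\Big/\Big(\mathfrak m\otimes H'+\sum_{D\in\mathcal D}(D+T_D)(H\otimes H')\Big).$$
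When $v(0)=0$, the operator $D+T_D$ reduces modulo $\mathfrak m$ to an operator $D^0$ on $H'$. By (4.1),
$$\begin{aligned}Q^i[v]^0&=Q'^i[v]-rB'^{*i}(v/x),\\ L[v]^0&=L'[v]+rF'(v/x)+(r(g-1)-d)A'(v/x)+(1-g)\sum_{s,s'}v[y_s,y_{s'}].\end{aligned}\tag{5.1}$$
Thus $W=H'/\sum_{D\in\mathcal D} D^0H'$. Note that $L_0^0=\operatorname{wt}+c$ is invertible.

The operator $D^0$ is the Lie derivative along $D'$ of densities $\phi\,\Omega_0\,dy\,d\eta$, where
$$\Omega_0=\Delta^{1-g}\prod_sy_s^{r(g-1)-d+rw'_s}\exp(-r\theta(\eta_s)/y_s).$$
In particular, if $\phi D'$ is even, then $D^0\phi$ is, up to sign, the divergence of the vector field $\phi D'$ with respect to $\Omega_0$.

Let $h_n\in S$ denote the complete symmetric polynomials.

**Lemma 5.1.** *The inclusion $S\subset H'$ induces an isomorphism $S/(\sigma)\cong W$. The image of $J$ in $W$ corresponds to the ideal generated by the $h_n$ with $n\ge l$. Hence the $s_\lambda$ of Section 3 form a basis of the quotient of $W$ by the image of $J$.*

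*Proof.* We write $\equiv$ for equality in $W$.

*Step 1: reduction to $S$.* Filter $H\otimes H'$ by giving the generators of types $A,B,F$ the orders $0,1,2$. By (2.1), the derivations do not raise the order. By (5.1), a product $F'(x^n)\chi$ or $B'^i(x^{n-1})\chi$ with $n\ge1$ is congruent to an element of $\mathbb QD\chi+S\chi$, for some $D\in\mathcal D$. Induction on the order shows that $S$ maps onto $W$. In particular, $W$ has no odd part.

The ideal $J$ is stable under the derivations. It is generated by part of a system of free generators which defines the same filtration. The same induction therefore shows that its image is spanned by the $S$-multiples of the Künneth components of the $c_n(E-E')$ with $n>l$.

*Step 2: $\sigma S\equiv0$.* Put
$$v=x\big(p(x)-p(0)\big),\qquad v^i=x\sum_s\eta_s^i\,p(x)/(x-y_s).$$
These polynomials have coefficients in $H'$, and are divisible by $x^2$ and $x$ respectively. Evaluation at the $y_s$ gives the identity of vector fields
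$$L'[v]-\tfrac12\sum_iQ'^i[v^i]=-p(0)L'_0 .$$
Multiply by $\phi\in S$ and take divergences. We obtain $L_0^0(\sigma\phi)\equiv0$, and hence $\sigma\phi\equiv0$ for homogeneous $\phi$.

*Step 3: there are no other relations.* Set $y_k=\eta_k=0$. Give $w'_1,\dots,w'_{k-1}$ rational values such that the numbers $n_s=(r-2)(g-1)-d+rw'_s$ are arbitrarily prescribed integers. By (5.1), this specialisation carries each $D^0$, for $D\in\mathcal D$, to the Lie derivative in the remaining variables for the density
$$\prod_{s\ne s'}(y_s-y_{s'})^{1-g}\prod_{s}y_s^{n_s}\exp(-r\theta(\eta_s)/y_s)\qquad(s,s'<k).$$
So we obtain a functional on $W$ by multiplying by this density, integrating over the $\eta_s$, and taking the residue in the region $|y_1|\gg\dots\gg|y_{k-1}|$.

As the $n_s$ vary, the values on $\phi\in S$ are non-zero multiples of all the Laurent coefficients of $\phi(y_1,\dots,y_{k-1},0)\prod(y_s-y_{s'})^{1-g}$. Thus $\phi\equiv0$ implies that $\sigma$ divides $\phi$.

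*Step 4: the image of $J$.* Put $h=\sum h_nt^n$ and $u(x)=t/(1-tx)$. Modulo $\mathfrak m$,
$$\sum_n(-t)^nc_n(E-E')=h\big(1+B'(u)+X\omega\big),\qquad X=F'(u)-\theta(B'(u))-td .$$
The first Künneth components contribute the ideal $(h_n:n>l)$, and the odd components contribute zero. It remains to reduce $\phi hX$, for homogeneous $\phi\in S$.

Let $\tau_m=\sum_s\big(ty_s/(1-ty_s)\big)^m$. Apply $Q^i[xu]^0$ to $B'^i(u)\phi h$ and sum over $i$. This gives
$$r\,\theta(B'(u))\,\phi h\equiv-gA'(xu^2)\,\phi h=-gt(\tau_1+\tau_2)\,\phi h .$$
Next take $v=x(u-t)$, which is divisible by $x^2$. Then
$$F'(v/x)=F'(u)-te,\quad A'(v/x)=t\tau_1,\quad \sum_{s,s'}v[y_s,y_{s'}]=t(2k\tau_1+\tau_1^2),\quad L'[v]h=t\tau_2h .$$
Combining the previous congruence with $L[v]^0(\phi h)\equiv0$, we find
$$r\phi hX\equiv t\phi h\Big(r(e-d)+(g-1)(\tau_1^2+\tau_2)+\big((k-l)(g-1)+d+g\big)\tau_1\Big)-t\sum_sy_s^2\,\partial_s\phi\,\partial_sh,$$
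where $\partial_s=\partial/\partial y_s$. Now $\tau_1h=t\partial_th$ and $(\tau_1^2+\tau_2)h=t^2\partial_t^2h$. So the coefficient of $t^{n+1}$ is
$$\kappa_n\phi h_n-\sum_sy_s^2\,\partial_s\phi\,\partial_sh_n,\tag{5.2}$$
where
$$\kappa_n=r(e-d)+(g-1)n(n-1)+n\big((k-l)(g-1)+d+g\big).$$

We claim that the sum in (5.2) equals $-\operatorname{wt}(\phi)\,\phi h_n$ modulo $(h_{n+1},h_{n+2},\dots)$. Both expressions are derivations in $\phi$, so it is enough to take $\phi=A'(x^m)$. The sum is then $mL'_mh_n$. The identity $y_s\partial_sh_n=\partial_sh_{n+1}-h_n$ gives
$$L'_mh_n=L'_{m-1}h_{n+1}-A'(x^m)h_n .$$
Iterating this until we reach $L_0'h_{n+m}=(n+m)h_{n+m}$ proves the claim.

So for $n\ge l$ the element (5.2) lies in $(h_l,h_{l+1},\dots)$. For $n=l$ it is $(\kappa_l+\operatorname{wt}\phi)\phi h_l$ modulo the higher $h_n$. Since $\kappa_l=c+l>0$, the image of $J$ is as stated.

Finally, $S/(\sigma)$ is the ring of symmetric polynomials in $k-1$ variables. Its quotient by the $h_n$ with $n\ge l$ is $H^*(Gr(k-1,r-2))$, which has the stated basis. ∎

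*Proof of Theorem 3.1(ii).* By (4.3) we have $q=P(0)-p(0)\tilde p(0)$. Proposition 4.2 therefore gives
$$\pi_{k,e+1}(\phi)=\pm\pi_{k,e}\big((P(0)-p(0)\tilde p(0))\phi\big)\qquad(\phi\in S).$$
Here $P(0)\in\mathfrak m$ and $p(0)=\pm\sigma$. By Lemma 5.1, the whole image of $\pi_{k,e+1}$ lies in $K$ for every $e\ge e_k$. By Lemma 2.2, $\pi_{k,e_k}(J)$ also lies in $K$. Proposition 2.1 and Lemma 5.1 now show that the $\pi_{k,e_k}(s_\lambda)$ span $I/K$. ∎

To prove independence, we separate the contributions of the different ranks.

**Lemma 5.2.** *Let $e=e_k$. Let $N\geq0$ satisfy $N\le(m-1)(g-2)$ for each $m\in\{k,l\}$ with $m\ge2$. There is an $H$-linear surjection*
$$\rho:I\to(H'\otimes H'')/(\text{weights}>N)$$
*such that $\rho\,\pi_{k,e}$ is the natural projection and $\rho\,\pi_{k',e'}=0$ for all other pairs $(k',e')$.*

*Proof.* For a sheaf $M$ put $\delta(M)=\deg M-(d/r)\operatorname{rk}M$. Let $\mathcal X$ be the stack of extensions of bundles $0\to E'\to E\to E''\to0$, with $E'$ of type $(k,e)$. Its cohomology is $H'\otimes H''$, and $\delta_0=\delta(E')$ lies in $(0,1]$. Let $\mathcal X^\circ$ be the open substack where all non-zero proper subbundles of $E'$ have $\delta\le0$, and all those of $E''$ have $\delta\le-\delta_0$.

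At a point of $\mathcal X^\circ$, a subsheaf of $E$ with non-zero image in $E''$ has $\delta\le\delta_0-\delta_0=0$. So every subsheaf with $\delta>0$ is contained in $E'$, has rank $k$, and hence equals $E'$. Thus $\mathcal X^\circ$ is open in the stratum of type $(k,e)$ and meets no other $Y_{k',e'}$. It is therefore open in the unstable locus $Y$. Restriction and the Thom isomorphism give a map
$$I=H^*_Y(Bun_{r,d})\to H^{*-2c}(\mathcal X^\circ),$$
which sends $\pi_{k,e}(\phi)$ to $\phi|_{\mathcal X^\circ}$ and kills the other images.

Apply the dimension formula for $Quot$ in rank $k$. The bundles $E'$ having a subbundle $M$ of rank $i$ with $\delta(M)>0$ form a locus of codimension at least
$$i(k-i)(g-1)+k\delta(M)-i\delta_0>(k-1)(g-2).$$
Similarly, the excluded bundles $E''$ have codimension at least
$$i(l-i)(g-1)+l\delta(M)+i\delta_0>(l-1)(g-2).$$
So $H^*(\mathcal X)\to H^*(\mathcal X^\circ)$ is injective in weights at most $N$. The lemma now follows from Proposition 2.1. ∎

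*Proof of Theorem 3.1(iii).* If $g\ge r-1$, Lemma 5.2 applies with $N=(k-1)(l-1)$. Suppose that a homogeneous sum $\sum_k\pi_{k,e_k}(\phi_k)$ lies in $K$, where each $\phi_k$ is a combination of the $s_\lambda$. By Propositions 2.1 and 4.1, $K$ is the sum of the images under the maps $\pi$ of the subspaces defining $W$. Applying $\rho$, we see that $\phi_k$ vanishes in the quotient of $W$ by the image of $J$. So $\phi_k=0$, by Lemma 5.1. ∎

## 6. Remaining proofs

*Proof of Corollary 3.2.* The listed operators preserve $\bar I^{Sp}$. Let $V$ be the span of the elements obtained from the $\zeta_g^{k,\lambda}$ by repeated application of the $\bar L_n$. It consists of invariants. The $\bar Q^i_n$ anticommute, since their coefficients in terms of the roots depend only on the $x_j$. By Theorem 3.1, (4.2) and the commutation rules, the equivariant map
$$\bar H\otimes\Lambda(\bar Q_1,\bar Q_2,\dots)\otimes V\to\bar I$$
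is onto. It is therefore onto on invariants.

The invariants of the first two factors are generated by $\bar H^{Sp}$ and the two kinds of contraction in the statement. A product of contractions acts as the composite of the corresponding operators, up to invariant terms involving fewer $\bar Q$'s. Induction on the number of $\bar Q$'s finishes the proof. ∎

For Theorem 3.4, let $\mathfrak a\subset H$ be the ideal generated by the $b_1^i$ and the invariants of positive degree. Then $(I/\mathfrak aI)^{Sp}$ is the space of minimal generators of the ideal $\bar I^{Sp}\subset\bar H^{Sp}$.

The ring $(H'\otimes H'')/(b_1^i)$ is free on its even generators and $r-1$ vectors. Form the polynomial ring on these even generators and on the pairings of the vectors. Let $R_{k,e}$ be its quotient by the expressions for the $a_n$, for $f_2,\dots,f_r$ and for the $\gamma_{mn}$. The graded ring $R_{k,e}$ does not depend on $g$. By the fundamental theorem, it maps onto $((H'\otimes H'')/\mathfrak a)^{Sp}$, and does so isomorphically in weights at most $g$.

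By Lemma 2.2, the image of $\pi_{k,e}$ modulo that of $\pi_{k,e+1}$ contributes to $(I/\mathfrak aI)^{Sp}$ a quotient of $R_{k,e}$, with weights shifted by $c(k,e)$.

*Proof of Theorem 3.4(i).* The case $r=2$ is Remark 3.3. Let $r\ge3$, and suppose that $R/I_g$ is a complete intersection. The ring $R$ has $n=(r-1)(r+4)/2$ generators, whose weights add up to $(r^2-1)(1+r/2)$. The top weight of $R/I_g$ is $(r^2-1)(g-1)$. Hence the $n$ minimal relations have mean weight
$$\frac{(r+1)(2g+r)}{r+4}\le c_0+2,\qquad\text{where } c_0=(r-1)(g-1).\tag{6.1}$$

By coprimality, $c(1,e_1)$ and $c(r-1,e_{r-1})$ are $c_0+j$ and $c_0+r-j$ for some $0<j<r$. Every other $c(k,e)$ is at least $c_0+3$. For $k=1$ or $r-1$, the ring $R_{k,e}$ has dimension 2 in weight 1. So $\bar I^{Sp}$ has no minimal generator of weight at most $c_0$, at most one of weight $c_0+1$, and at most three of weight $c_0+2$.

The kernel of $R\to\bar H^{Sp}$ has the generators $\gamma_{22}^{g+1}$ and $\gamma_{22}^g\gamma_{23}$, of weights $3g+3$ and $3g+4$. Its other generators have higher weight. If $3g+4\le c_0+1$, these two belong to a minimal generating set of $I_g$. This is impossible, since they have a common factor.

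So $3g+3\ge c_0+1$, and no relation has weight less than $c_0+1$. Suppose that $3g+3>c_0+2$. Then at most one minimal relation has weight below $c_0+2$, and at least $n-4\ge3$ have weight above it. Suppose instead that $3g+3\le c_0+2$. Then $r\ge5$, at most two have weight below $c_0+2$, and at least $n-6\ge12$ have weight above it. Both cases contradict (6.1). ∎

Part (ii) needs two further lemmas.

**Lemma 6.1.** *If $k\le l$, then $R_{k,e}$ has Krull dimension $kl+\binom k2-1$. For $k\geq l$ the same holds with $k$ and $l$ exchanged.*

*Proof.* Use subscripts $(1)$ and $(2)$ for the polynomials $P,b,f$ of the two summands. Then
$$P=P_{(1)}P_{(2)},\quad b=P_{(2)}b_{(1)}+P_{(1)}b_{(2)},\quad f=P_{(2)}f_{(1)}+P_{(1)}f_{(2)}+\langle b_{(1)},b_{(2)}\rangle .$$
At a point of $\operatorname{Spec}R_{k,e}$ we have $P_{(1)}=y^k$ and $P_{(2)}=y^l$. So $b=y^kb_{(3)}$, where $b_{(3)}=y^{l-k}b_{(1)}+b_{(2)}$. This has degree at most $l-2$, because $b_1=0$.

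As our $r-1$ vectors, take the $k$ coefficients of $b_{(1)}$ and the $l-1$ coefficients of $b_{(3)}$. The equations $\gamma_{mn}=0$ say that the latter pair to zero among themselves. This leaves $\binom{k+1}2+k(l-1)$ pairings, and there are $k-1$ free coefficients in $f_{(1)}$.

The remaining equation $f=dy^{r-1}$ determines $f_{(2)}$, provided that $y^k$ divides
$$\langle b_{(1)},b_{(3)}\rangle-y^{l-k}\langle b_{(1)},b_{(1)}\rangle .$$
These $k$ linear conditions are independent. For $l=1$ this is clear. For $l\ge2$, each involves a different pairing with the constant term of $b_{(3)}$. The dimension is therefore $\binom{k+1}2+k(l-1)+(k-1)-k$. ∎

The largest of these dimensions is $\nu(r)$, attained at $k=\lfloor r/2\rfloor$.

**Lemma 6.2.** *If $e\ge e_k$, the invariants in the image of $\pi_{k,e+5k}$ lie in $\mathfrak aI$.*

*Proof.* Raising each $w'_s$ by one multiplies $\Omega$ by $\prod P(y_s)$, which is $\sigma^r$ modulo $\mathfrak a$. Put $M=(H/\mathfrak a)\otimes H'$. Let $M_0$ be the kernel of the map $M\to I/\mathfrak aI$ induced by $\pi_{k,e}$; it is an $H$-submodule. By (2.2), it is enough to show that $\sigma^{5r}M^{Sp}\subset M_0$.

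Let $D=L[v]$ or $Q^i[v]$, with $v$ divisible by $x^{2r}$. The action of $D$ on $H$ depends only on the remainder of $v$ modulo $P^2$, and the coefficients of this remainder lie in $(a_1,\dots,a_r)$. Hence $D(H)\subset\mathfrak a$ and $D(I)\subset\mathfrak aI$. Reducing (4.1) modulo $\mathfrak a$, we find that $D+T_D$ acts on $M$ as $D^0+D'(\Phi)$, where
$$\Phi=\sum_s\sum_{n=0}^{r-1}\langle\eta_s,B(x^n)\rangle\,y_s^{-n-1}\in\sigma^{-r}M .$$
So the image of this operator lies in $M_0$.

The polynomial $(p(x)^2-p(0)^2)^{2r}$ is divisible by $x^{2r}$ and is congruent to $\sigma^{4r}$ modulo $p(x)^2$. So for $D=L_0$, or $D=Q_n^i$ with $n\geq 1$, the vector field $\sigma^{4r}D'$ is an $S$-combination of those just considered. The description of $D^0$ as a Lie derivative then gives
$$\big(D^0+D'(\Phi)\big)(\sigma^{4r}M)\subset M_0.\tag{6.2}$$

Let $\mathfrak b\subset M$ be the ideal generated by the $b_m^i$. We claim that $\sigma^{4r}\mathfrak b^{Sp}\subset M_0$. The operators $(Q^i_n)^0$ anticommute with each other and commute with $S$. By (5.1) and induction on the order, they generate $H'$ from $H'^{Sp}$. Since the $\gamma_{mn}$ vanish in $M$, the fundamental theorem shows that $\mathfrak b^{Sp}$ is spanned by elements of the form $\sum_ib_m^i(Q_n^i)^0\phi$. Also $\sum_ib_m^iQ'^i_n(\Phi)=0$, because it is a combination of pairings of the $b$'s. The claim now follows from (6.2).

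Finally, apply (6.2) with $D=L_0$ to $\sigma^{5r}\phi$, where $\phi\in M^{Sp}$. The term $L'_0(\Phi)\sigma^{5r}\phi$ lies in $\sigma^{4r}\mathfrak b^{Sp}$. Hence $L_0^0(\sigma^{5r}\phi)\in M_0$. The operator $L_0^0$ is $c$ plus the weight in $H'$, so it is invertible on $\sigma^{5r}M^{Sp}$. ∎

*Proof of Theorem 3.4(ii).* In a finitely generated connected graded algebra of Krull dimension $\nu$, the part of weight at most $N$ has dimension of order exactly $N^\nu$.

Since $R/I_g$ vanishes above weight $(r^2-1)(g-1)$, all minimal relations have weight $O(g)$. By Lemma 6.2, only the pairs $(k,e)$ with $e_k\le e<e_k+5k$ contribute to $(I/\mathfrak aI)^{Sp}$. This set of pairs does not depend on $g$, and by Lemma 6.1 each pair contributes $O(g^{\nu(r)})$. The kernel of $R\to\bar H^{Sp}$ needs at most $\binom{2g+r}{r-2}$ further generators, and $r-2\le\nu(r)$. This proves the upper bound.

For the lower bound, apply Lemma 5.2 with $k=\lfloor r/2\rfloor$ and $N=g-2$. The map $\rho$ is equivariant, because the maps $\pi$ are. It therefore sends $(I/\mathfrak aI)^{Sp}$ onto the part of $R_{k,e_k}$ of weight at most $g-2$. By Lemma 6.1, the dimension of this space has order $g^{\nu(r)}$. ∎
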